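\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\til}{\widetilde}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Non-identification of anisotropic media from Cauchy data]{Non-identification of anisotropic media from Cauchy data for the Maxwell and elasticity systems}
\author{Claude}
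\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the time-harmonic Maxwell system and the system of static elasticity, with smooth positive definite anisotropic coefficients. We show that, unlike connection Laplacians, neither is determined up to gauge by its Cauchy data space. At every frequency there are explicit birefringent media with the Cauchy data of the vacuum. In every dimension $n\geq 2$ there are families of elasticity tensors, with any number of parameters, which agree near the boundary and have the same Cauchy data. In the other direction, a generic constant elasticity tensor is determined among all nearby smooth tensors, and in the plane we find exactly which constant tensors have this property.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\rr^3$ be a bounded domain with smooth boundary and outer unit normal $\mathbf n$, and fix $\omega>0$. A \emph{medium} is a pair $(\eps,\mu)$ of smooth fields of real, symmetric, positive definite matrices on $\overline\Omega$. The associated Maxwell system is
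\begin{equation}\label{maxwell}
\curl E=i\omega\mu H,\qquad \curl H=-i\omega\eps E,
\end{equation}
and its Cauchy data space is
\[
\mc C_{\eps,\mu}:=\{(\mathbf n\times E,\mathbf n\times H)|_{\pl\Omega};\ E,H\in L^2(\Omega,\cc^3)\textrm{ solve \eqref{maxwell}}\}.
\]
A diffeomorphism $F$ of $\overline\Omega$ which fixes the boundary acts by
\[
F_*\eps=\Big(\frac{DF\,\eps\,DF^{t}}{\det DF}\Big)\circ F^{-1},
\]
and likewise on $\mu$. This preserves the Cauchy data space, and we call the two media \emph{gauge equivalent}. The anisotropic Calder\'on problem for \eqref{maxwell} asks whether media with the same Cauchy data are always gauge equivalent.

On a smooth bounded domain $\Omega\subset\rr^n$, $n\geq2$, an \emph{elasticity tensor} is a smooth real field $C_{ijkl}=C_{jikl}=C_{klij}$ which is positive definite on symmetric matrices. With $e(u)$ the symmetric part of $\nabla u$, its Cauchy data space is
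\[
\mc C_C:=\{(u,Ce(u)\mathbf n)|_{\pl\Omega};\ u\in H^1(\Omega,\rr^n),\ \dv (Ce(u))=0\}.
\]
A general change of variables destroys the form of this system \cite{MBW}, so here the question is whether $\mc C_C$ determines $C$ itself.

For the connection Laplacian with potential on a line bundle over a Riemann surface, Guillarmou--Tzou \cite{GT} proved that Cauchy data agree exactly when the operators are gauge equivalent. Albin--Guillarmou--Tzou--Uhlmann \cite{AGTU} extended this to bundles of any rank. The recent preprints \cite{O1,O2} announce the same principle in dimension $n\geq3$, for a smooth metric and for a metric together with a unitary connection of rank two. All these Laplacians have scalar principal symbol. Maxwell's equations and elasticity are the basic systems for which this fails, and the uniqueness theorems available for them assume extra structure. Ola--P\"aiv\"arinta--Somersalo \cite{OPS} treat scalar $\eps,\mu$, and Kenig--Salo--Uhlmann \cite{KSU} treat $\eps,\mu$ in one known conformal class of product type. For isotropic elasticity we refer to Nakamura--Uhlmann \cite{NU}, Eskin--Ralston \cite{ER} and Imanuvilov--Yamamoto \cite{IY}, and for piecewise constant anisotropic tensors to C\^arstea--Honda--Nakamura \cite{CHN}. To our knowledge both questions were open for general smooth coefficients.

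We show that the answer is negative in both cases. Throughout, $r=|x|$ and $\nu=x/r$.

\begin{theorem}\label{thM}
Let $\omega>0$.\\
(i) Assume that $\Omega$ contains the closed unit ball. Let $\gamma(r)>0$ be smooth, constant near $0$ and equal to $1$ for $r\geq1$. Set
\[
\beta=\frac{\gamma'}{2\omega\gamma},\qquad s(r)=r-\frac1\omega\arctan\beta(r),
\]
and assume $s'>0$. Then the medium
\begin{equation}\label{invisible}
\eps=\gamma I,\qquad
\mu=\frac{1+\beta^2}{\gamma}\Big(s'\,(I-\nu\otimes\nu)+\frac{s^2}{r^2s'}\,\nu\otimes\nu\Big)
\end{equation}
satisfies $\mc C_{\eps,\mu}=\mc C_{I,I}$. It is not gauge equivalent to the vacuum $(I,I)$ unless $\gamma\equiv1$.\\
(ii) Let $(\eps,\mu)$ be any medium which is rotation invariant on some spherical shell contained in $\Omega$. Then $(\eps,\mu)$ is a $C^\infty$ limit of media which have the same Cauchy data space, agree with it outside the shell, and are not gauge equivalent to it.
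\end{theorem}

The condition $s'>0$ holds for any given $\omega$ if $\gamma$ is $C^2$ close to $1$, and for any given $\gamma$ if $\omega$ is large. So at high frequency every such dielectric lens can be made invisible to all incident waves by a smooth non-degenerate permeability. By Proposition \ref{twofreq}, no example of this kind works at two frequencies.

In the statements on elasticity, $\lambda$ and $\mu$ denote Lam\'e constants, with $\mu>0$ and $n\lambda+2\mu>0$, and $C^{\rm iso}e=\lambda(\tr e)I+2\mu e$.

\begin{theorem}\label{thE}
Let $n\geq3$ and $N_0\geq 1$.\\
(i) Every $C^\infty$ neighbourhood of $C^{\rm iso}$ contains a smooth $N_0$-parameter family of pairwise distinct elasticity tensors which equal $C^{\rm iso}$ near $\pl\Omega$ and all have the same Cauchy data space.\\
(ii) If $\Omega$ is a ball, there is also an $N_0$-parameter family of pairwise distinct elasticity tensors, real analytic on $\overline\Omega$, with the same Cauchy data space.
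\end{theorem}

In the plane the examples are explicit and have the data of the homogeneous body. Let $e^\circ$ be the trace-free part of $e$.

\begin{theorem}\label{thP}
Let $\Omega\subset\rr^2$ contain the closed unit disc, let $K=\lambda+\mu$, and let
\[Ce=K(\tr e)I+2Ge^\circ,\]
where $G(x)$ is a smooth rotation invariant field of positive definite symmetric endomorphisms of the trace-free symmetric matrices. Assume that $G=\mu$ near $0$ and for $r\geq1$, and that the eigenvalues $\mu_1,\mu_2$ of $G$ satisfy
\begin{equation}\label{LC}
\Big(\frac1{\mu_1}+\frac1K\Big)\Big(\frac1{\mu_2}+\frac1K\Big)=\Big(\frac1\mu+\frac1K\Big)^2 .
\end{equation}
Then $\mc C_C=\mc C_{C^{\rm iso}}$.
\end{theorem}

Anisotropy of the background works in favour of uniqueness. Call a constant elasticity tensor $C^0$ \emph{locally rigid} if for every $\Omega$ there are $k$ and $\epsilon_0>0$ such that $\mc C_C=\mc C_{C^0}$ and $\|C-C^0\|_{C^k(\overline\Omega)}<\epsilon_0$ imply $C=C^0$. No structure is assumed on $C$.

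\begin{theorem}\label{thR}
If $n\geq3$, all constant elasticity tensors outside a proper algebraic subset are locally rigid. If $n=2$, a constant elasticity tensor is locally rigid if and only if it is not obtained from an isotropic one by a linear change of variables $x\mapsto Lx$, $u\mapsto (L^{t})^{-1}u$.
\end{theorem}

We do not know whether $C^{\rm iso}$ itself is locally rigid when $n\geq3$, since Theorem \ref{thE} does not say that it belongs to the family. Our examples also leave open the possibility of uniqueness for generic variable coefficients.

Let us describe the closest earlier work. Nakamura--Tanuma \cite{NT} showed that the principal symbol of the elastic Dirichlet-to-Neumann map need not determine $C$ at the boundary. Ikehata \cite{Ik} studied the linearized problem at a constant tensor for plates, which is equivalent to plane elasticity, and found that it is injective exactly when the characteristic roots are simple. The case $n=2$ of Theorem \ref{thR} is the nonlinear form of that dichotomy. Relation \eqref{LC} is known from the theory of planar polycrystals, see Lurie--Cherkaev \cite{LuC}. Local rigidity of flat and conformally flat metrics in the scalar problem is proved in \cite{Lin,MS}.

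Daud\'e--Enciso--Helffer--Kamran--Nicoleau \cite{DEHKN} give counterexamples for the scalar equation at a fixed non-zero frequency. The medium \eqref{invisible} differs from the vacuum already in the type of its principal symbol: it has two distinct characteristic cones, where the vacuum has a double one. The separation of polarizations and the Liouville transformation used for Theorem \ref{thM} are classical. Steering the two polarizations independently in a radial medium appears, in geometrical optics, in Danner--Tyc--Leonhardt \cite{DTL}.

As in \cite{GT}, we begin by reducing to first order systems. The Maxwell system splits into two parts, and we show that they can be moved by two \emph{different} diffeomorphisms and then reassembled into a Maxwell system. In plane elasticity, \eqref{LC} makes the first order system complex linear, so that it does not couple the holomorphic and anti-holomorphic parts. In higher dimension we require the space of regular solutions to depend polynomially on the degree of the spherical harmonic. This leaves one of the five elastic moduli as a free function, while the Cauchy data depend on only thirteen numbers.

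Section \ref{secM} treats the Maxwell system. Section \ref{secP} proves Theorem \ref{thP}, Section \ref{secE} proves Theorem \ref{thE}, and Section \ref{secR} proves Theorem \ref{thR}. Two standard estimates are proved in the appendix.

\section{The Maxwell System on a Shell}\label{secM}

Let $\mc I\subset(0,\infty)$ be an open interval. On the shell $\{r\in \mc I\}$, a rotation invariant medium has the form
\begin{equation}\label{layered}
\eps=a\,(I-\nu\otimes\nu)+\frac{p}{r^2}\,\nu\otimes\nu,\qquad
\mu=b\,(I-\nu\otimes\nu)+\frac{q}{r^2}\,\nu\otimes\nu,
\end{equation}
with $a,b,p,q$ positive functions of $r$. In the following computation, $\nabla$ and $\dv$ act on the unit sphere, $J=\nu\times\cdot$ and $\rot=-\dv J$. Write $E=E_\nu\nu+\be/r$ and $H=H_\nu\nu+\bh/r$, where $\be,\bh$ are tangent fields on the unit sphere depending on $r$. Then
\[
\curl E=r^{-2}(\rot\be)\,\nu+r^{-1}J(\pl_r\be-\nabla E_\nu).
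\]
Put $\bw=-iJ\bh$. The radial components of \eqref{maxwell} are
\begin{equation}\label{radialcomp}
E_\nu=\frac{\dv\bw}{\omega p},\qquad H_\nu=\frac{\rot\be}{i\omega q},
\end{equation}
and the tangential components become
\begin{equation}\label{ew}
\pl_r\be=\omega b\,\bw+\frac{\nabla\dv\bw}{\omega p},\qquad
\pl_r\bw=-\omega a\,\be-\frac{J\nabla\rot\be}{\omega q}.
\end{equation}

Choose $\xi,\eta:\mc I\to\rr^2$ with
\begin{equation}\label{xieta}
\xi'=\omega b\,\eta,\qquad \eta'=-\omega a\,\xi,\qquad \det(\xi,\eta)=1 .
\end{equation}
There is a unique pair $c=(c_1,c_2)$ of tangent fields with $\be=\xi\cdot c$ and $\bw=\eta\cdot c$. On each sphere we take the Hodge decomposition $c=c^++c^-$, with $c^+$ a pair of gradients and $c^-$ divergence free. Writing $v^\perp=(-v_2,v_1)$, we have $\xi^\perp\cdot\eta=1=-\eta^\perp\cdot\xi$. So \eqref{ew} is equivalent to the two uncoupled equations
\begin{equation}\label{split}
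\pl_rc^+=-\frac{\eta^\perp}{\omega p}\,\nabla\dv(\eta\cdot c^+),\qquad
\pl_rc^-=-\frac{\xi^\perp}{\omega q}\,J\nabla\rot(\xi\cdot c^-).
\end{equation}
The first involves only $p^{-1}\eta\otimes\eta\,dr$ and the second only $q^{-1}\xi\otimes\xi\,dr$. This is the source of the extra invariance.

\begin{proposition}\label{transform}
Let $B>0$ be a smooth function on $\mc I$. Assume that
\begin{equation}\label{cond}
\frac1B\Big(\xi-\frac{B'}{\omega aB}\,\eta\Big)=A\,\xi\circ s
\end{equation}
for a smooth function $A>0$ and an increasing diffeomorphism $s$ of $\mc I$. Define a second medium of the form \eqref{layered} by
\begin{equation}\label{newmedium}
\til a=B^2a,\qquad \til p=B^2p,\qquad \til b=A^2s'\,(b\circ s),\qquad \til q=\frac{A^2}{s'}\,(q\circ s).
\end{equation}
Then there is a linear bijection between the smooth solutions of \eqref{maxwell} on the shell for the two media. On any subinterval where $B$ is constant and $s(r)=r$, it is given by $(E,H)\mapsto(E/B,BH)$.
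\end{proposition}

\begin{proof}
Let $\til\eta=B\eta$, and let $\til\xi$ be the common value in \eqref{cond}. The left side of \eqref{cond} shows that $\til\eta'=-\omega\til a\,\til\xi$ and $\det(\til\xi,\til\eta)=1$. Differentiating the determinant, we see that $\til\xi'$ is a multiple of $\til\eta$. The factor is
\[
\det(\til\xi,\til\xi')=A^2s'\,\big(\det(\xi,\xi')\circ s\big)=\omega\til b .
\]
Thus $(\til\xi,\til\eta)$ satisfies \eqref{xieta} for the second medium. Moreover
\[
\frac{\til\eta\otimes\til\eta}{\til p}=\frac{\eta\otimes\eta}{p},\qquad
\frac{\til\xi\otimes\til\xi}{\til q}=s'\,\Big(\frac{\xi\otimes\xi}{q}\Big)\circ s .
\]
Hence $c$ solves \eqref{split} for the first medium if and only if $\til c=c^++c^-\circ s$ solves it for the second. This defines the bijection. Where $B$ is constant and $s(r)=r$, we have $A=1/B$ and $\til c=c$. So $\til\be=\be/B$ and $\til\bw=B\bw$ there, and \eqref{radialcomp} gives the same factors for the radial components.
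\end{proof}

\noindent\textbf{Proof of Theorem \ref{thM}.}
Solutions of \eqref{maxwell} are smooth in $\Omega$, because $\eps E$ and $\mu H$ are divergence free and the resulting div-curl systems are elliptic. It therefore suffices to find a bijection of smooth solutions which changes nothing near $\pl\Omega$.

(i) Take $\mc I=(0,r_1)$ with $r_1>1$ close to $1$. For the vacuum we have $a=b=1$ and $p=q=r^2$, and we choose $\xi=(\cos\omega r,\sin\omega r)$, $\eta=\xi^\perp$. With $B=\sqrt\gamma$, the left side of \eqref{cond} is
\[
B^{-1}(\xi-\beta\xi^\perp)=B^{-1}\sqrt{1+\beta^2}\;\xi\circ s .
\]
So \eqref{newmedium} is the medium \eqref{invisible}. The bijection of Proposition \ref{transform} is the identity for $r>1$, and it multiplies $E$ and $H$ by constants near $0$. It thus extends to a bijection of the solutions in $\Omega$, and $\mc C_{\eps,\mu}=\mc C_{I,I}$.

A medium gauge equivalent to the vacuum has $\eps=\mu$. For \eqref{invisible} this forces $s'=s/r$, hence $s=r$, $\beta=0$ and $\gamma\equiv1$.

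(ii) Take $B=1+\tau\chi$, where $0\leq\chi\in C_0^\infty(\mc I)$ is non-zero and $\tau>0$ is small. The argument of $\xi$ has derivative $\omega b/|\xi|^2>0$. So \eqref{cond} defines $A$ and $s$, which equal $1$ and $r$ outside the support of $\chi$ and converge to them in $C^\infty$ as $\tau\to0$. Proposition \ref{transform} gives a medium $(B^2\eps,\til\mu)$ with the same Cauchy data as $(\eps,\mu)$. In dimension three the number $\int_\Omega\det\eps\,dx$ is gauge invariant, and it is strictly larger for $B^2\eps$. \qed

\medskip
The next result shows that the restriction to one frequency is necessary for radial examples.

\begin{proposition}\label{twofreq}
Consider two rotation invariant media on the unit ball, equal to the vacuum near the boundary and to constant scalars near the centre. If their Cauchy data agree at two distinct frequencies, they are gauge equivalent.
\end{proposition}

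\begin{proof}
Let $Y$ be a spherical harmonic of degree $l\geq1$. For $\be=u(r)J\nabla Y$, and $\bw$ of the same form, \eqref{ew} reads $(u'/b)'+(\omega^2a-l(l+1)/q)u=0$. Put
\[
\sigma=\int_r^1(b/q)^{1/2}\,dr,\qquad \rho=(bq)^{1/4},\qquad u=\rho y .
\]
Then $\pl_\sigma^2y=((l+\frac12)^2+\mc V)y$ on $(0,\infty)$, where
\[
\mc V=\rho\,\pl_\sigma^2(\rho^{-1})-\tfrac14-\omega^2aq=O(e^{-2\sigma}).
\]
Regularity at the centre selects the decaying solution. So the Cauchy data give the Weyl function $m(k)=\pl_\sigma y(0)/y(0)$ at $k=l+\frac12$. Since $m(k)+k$ is bounded and holomorphic in a right half-plane, these values determine $m$. By the Borg--Marchenko theorem, $m$ determines $\mc V$ (see \cite{Si} for both facts).

Two frequencies therefore give $aq$ and $\rho\,\pl_\sigma^2(\rho^{-1})$ as functions of $\sigma$. They also give $\rho$, which is known near $\sigma=0$. Hence the map $s=\sigma_1^{-1}\circ\sigma_2$ pulls back the forms $a_1dr$, $b_1dr$, $dr/q_1$ of the first medium to those of the second. The gradient modes give in the same way a map which does this for $a_1dr$, $b_1dr$, $dr/p_1$. The two maps coincide, since both fix $r=1$ and pull back $a_1dr$ to $a_2dr$. Finally $s$ is linear near $0$, so $x\mapsto s(r)\nu$ is a gauge equivalence.
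\end{proof}

\section{Reduction of Plane Elasticity to a First Order System}\label{secP}

We identify $\rr^2$ with $\cc$, and a trace-free symmetric matrix with first row $(v_1,v_2)$ with the number $v_1+iv_2$. Let $\pl=\pl_z$ and $\bar\pl=\pl_{\bar z}$. For $u=u_1+iu_2$ we have $\tr e(u)=2\,{\rm Re}\,\pl u$ and $e(u)^\circ=\bar\pl u$. The equation $\dv(Ce(u))=0$ becomes
\[
\bar\pl\,(2K\,{\rm Re}\,\pl u)+\pl\,(2G\bar\pl u)=0 .
\]
On a disc, it holds if and only if there is a complex function $\psi$ with
\begin{equation}\label{upsi}
\pl\psi=2K\,{\rm Re}\,\pl u,\qquad \bar\pl\psi=-2G\,\bar\pl u .
\end{equation}

\begin{lemma}\label{complexlinear}
Assume \eqref{LC}, and put $k=1+\mu/K$. The invertible substitution
\[f=\psi+2\mu u,\qquad \bar h=2k\psi-f\]
transforms \eqref{upsi} into
\begin{equation}\label{fh}
\bar\pl h=\pl f,\qquad \bar\pl f=\alpha\,\pl h ,
\end{equation}
where $\alpha$ is smooth, $|\alpha|<1$, and $\alpha=0$ wherever $G=\mu$.
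\end{lemma}

\begin{proof}
After conjugation, the first equation of \eqref{fh} says $k\pl\psi={\rm Re}\,\pl f$. This means that $\pl\psi$ is real and $(k-1)\pl\psi=2\mu\,{\rm Re}\,\pl u$, which is the first equation of \eqref{upsi}.

Let $\Gamma=(G^{-1}+K^{-1})/(\mu^{-1}+K^{-1})$. The second equation of \eqref{upsi} is equivalent to
\[
\bar\pl f=(1-\mu G^{-1})\bar\pl\psi=k(1-\Gamma)\bar\pl\psi .
\]
Since $2k\bar\pl\psi=\bar\pl f+\overline{\pl h}$, this is $\bar\pl f=(1+\Gamma)^{-1}(1-\Gamma)\,\overline{\pl h}$. By \eqref{LC}, the positive definite map $\Gamma$ has determinant $1$. Hence $(1+\Gamma)^{-1}(1-\Gamma)$ is symmetric, trace-free and of norm less than $1$. It is therefore of the form $v\mapsto\alpha\bar v$ with $|\alpha|<1$.
\end{proof}

We shall use twice the following observation. If two tensors agree outside a ball compactly contained in $\Omega$, and have the same Cauchy data on that ball, then they have the same Cauchy data on $\Omega$. Indeed, one replaces a solution inside the ball by the solution for the other tensor with the same displacement and traction.

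\medskip
\noindent\textbf{Proof of Theorem \ref{thP}.}
Rotation invariance of $G$ means that $\alpha=\alpha_0(r)e^{4i\theta}$. For $j\in\zz$, a mode $f=F(r)e^{ij\theta}$, $h=H(r)e^{i(j-2)\theta}$ solves \eqref{fh} if and only if
\[
H'-\tfrac{j-2}{r}H=F'+\tfrac jrF,\qquad F'-\tfrac jrF=\alpha_0\big(H'+\tfrac{j-2}{r}H\big).
\]
Since $\alpha_0\neq1$, this is a regular system of ordinary differential equations on $r>0$. On an interval where $\alpha_0=0$, its solutions are spanned by
\[
(f,h)=(z^j,\,j\bar zz^{j-1})\quad\textrm{and}\quad (f,h)=(0,\,z^{j-2}).
\]

We claim that every polynomial solution of \eqref{fh} with $\alpha\equiv0$ agrees, on $r\geq1$, with a smooth solution of \eqref{fh} on $\cc$ for the given $\alpha$. It suffices to consider a single mode. For $j<0$ there is no non-zero polynomial solution. For $j=0$ and $j=1$ the polynomial solutions are the multiples of $(1,0)$ and of $(z,\bar z)$, and these solve \eqref{fh} for every $\alpha$. For $j\geq2$, continue the mode inwards from $r=1$ by the differential equation. Near $0$ it is a combination of the two solutions above, and both are polynomials. This proves the claim.

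So every polynomial solution for $C^{\rm iso}$ has the same displacement and traction on the unit circle as a solution for $C$. These displacements include all trigonometric polynomials. Indeed, the map $v\mapsto\dv C^{\rm iso}e((1-r^2)v)$ is injective on polynomial fields of bounded degree, hence bijective. By density the Cauchy data agree on the unit disc, and hence on $\Omega$. \qed

\section{Polynomial Families of Solutions in Dimension $n\geq3$}\label{secE}

Let $d=n-1$. For a symmetric matrix $e$, let $e_0=e\nu\cdot\nu$ and let $e_1$ be the tangential part of $e\nu$. Let $\tau$ and $e_2$ be the trace and the trace-free part of the restriction of $e$ to $\nu^\perp$. We consider the tensors
\begin{equation}\label{TI}
Ce:e=a^{-1}(e_0+b\tau)^2+c\,\tau^2+4g^{-1}|e_1|^2+2N|e_2|^2,
\end{equation}
where the five moduli are functions of $r$ and $a,c,g,N>0$. We put $h=2N(d-1)/d$. The tensor $C^{\rm iso}$ corresponds to
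\begin{equation}\label{isovalues}
a=\frac1{\lambda+2\mu},\quad b=\frac{\lambda}{\lambda+2\mu},\quad c=2\mu\Big(b+\frac1d\Big),\quad g=\frac1\mu,\quad N=\mu .
\end{equation}

We first separate variables. Let $t=\log r$, denote $\pl_t$ by a dot, and put $\kappa=l(l+d-1)$, so that $\kappa-d=(l-1)(l+d)$. Vector fields on the unit sphere $S^d$ with values in $\rr^n$ have an orthogonal basis made of the fields $Y\nu$, $\nabla Y$ and $T$. Here $Y$ is a normalized spherical harmonic of degree $l\geq0$ (with $\nabla Y$ omitted for $l=0$). The field $T$ is a normalized divergence free eigenfield of the Hodge Laplacian $\Delta_H$, with eigenvalue $(l+1)(l+d-2)$, $l\geq1$. For $u=UY\nu+V\nabla Y+WT$ we have
\[
re_0=\dot UY,\qquad 2re_1=(\dot V-V+U)\nabla Y+(\dot W-W)T,
\]
and the tangential block of $re(u)$ is $UY\,{\rm Id}+V\nabla^2Y+W\,{\rm sym}\nabla T$. On $S^d$, Bochner's formula reads
\[
2\langle {\rm sym}\nabla X,{\rm sym}\nabla X'\rangle=\langle\Delta_HX,X'\rangle+\langle\dv X,\dv X'\rangle-2(d-1)\langle X,X'\rangle .
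\]
It follows that the energy splits into the modes. With $\theta:=d\cdot U-\kappa V$, their densities with respect to $r^{n-2}dt$ are
\begin{gather*}
a^{-1}(\dot U+b\theta)^2+c\theta^2+\kappa g^{-1}(\dot V-V+U)^2+h\kappa(\kappa-d)V^2,\\
g^{-1}(\dot W-W)^2+N(\kappa-d)W^2 .
\end{gather*}
Write the traction as $rCe(u)\nu=PY\nu+S\nabla Y+RT$. The Euler--Lagrange equations are
\begin{equation}\label{spheroidal}
\begin{aligned}
\dot V&=V-U+gS, &\qquad \dot S&=-d\cdot S-(bP+c\theta)+h(\kappa-d)V,\\
\dot U&=aP-b\theta, & \dot P&=-(d-1)P+d\cdot(bP+c\theta)+\kappa S,
\end{aligned}
\end{equation}
and
\begin{equation}\label{toroidal}
\dot W=W+gR,\qquad \dot R=-d\cdot R+N(\kappa-d)W .
\end{equation}
For $l=0$ only the equations for $(U,P)$ are relevant, and they do not involve $V$ and $S$.

We write \eqref{spheroidal} as $\dot y=\mc Ay$ with $y=(V,U,S,P)$, and we regard $l$ as an indeterminate. The form
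\[
[y,y']=PU'-UP'+\kappa(SV'-VS')
\]
satisfies
\begin{equation}\label{symplectic}
[\mc Ay,y']+[y,\mc Ay']=-(n-2)[y,y'] .
\end{equation}

Let $\mc E_j$ be the space of vectors $(V,U,S,P)$ of real polynomials in $l$ of degrees at most $(j,j+1,j+1,j+2)$. Let $\pi_j:\mc E_j\to\rr^4$ extract the coefficients of exactly these degrees. Then $\dim\mc E_0=8$ and $\ker\pi_1=\mc E_0$. By inspection, $\mc A$ maps $\mc E_0$ to $\mc E_1$, and $\pi_1\mc A=\mc A_\infty\pi_0$, where
\[
\mc A_\infty(V,U,S,P)=\big(gS-U,\ aP+bV,\ (c+h)V-bP,\ S\big).
\]
For $y,y'\in\mc E_0$, the polynomial $[y,y']$ has degree at most $3$. Its coefficient of $l^3$ is $[\pi_0y,\pi_0y']_\infty$, where $[\,,]_\infty$ is the symplectic form on $\rr^4$ obtained by replacing $\kappa$ with $1$.

The isotropic medium provides two elements of $\mc E_0$:
\begin{gather*}
y_1^0=\big(1,\ l,\ 2\mu(l-1),\ 2\mu l(l-1)\big),\qquad y_2^0=(0,U_2,S_2,P_2),\\
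U_2=(\lambda+3\mu)l+(n-2)\mu,\qquad S_2=\mu(2\mu l-4\mu-n\lambda),\\
P_2=2\mu(l-1)U_2-(l+n-2)S_2 .
\end{gather*}
They come from the classical solutions $\nabla p$ and $r^2\nabla p+{\rm const}\cdot xp$, where $p$ is a harmonic polynomial of degree $l$. Let $D=(\lambda+\mu)(l+n)+2\mu$. Substitution in \eqref{spheroidal} with the values \eqref{isovalues} gives
\begin{equation}\label{isosol}
[y_1^0,y_2^0]=0,\qquad \mc Ay_1^0=(l-1)y_1^0,\qquad \mc Ay_2^0=(l+1)y_2^0-Dy_1^0 .
\end{equation}
To check this, use $D=U_2-S_2/\mu$, and note that $bP+c\theta$ equals $-2\mu l(l-1)/d$ for $y_1^0$ and $2\mu(l-1)D-(l+n)S_2$ for $y_2^0$.

\begin{lemma}\label{manifold}
Near $(y_1^0,y_2^0)$, the set $\mc M=\{(y_1,y_2)\in\mc E_0^2;\ [y_1,y_2]=0\}$ is a real analytic manifold of dimension $12$.
\end{lemma}

\begin{proof}
Varying only the components $P$ changes $[y_1,y_2]$ by $U_2\,\delta P_1-l\,\delta P_2$. Since $n\geq3$, the polynomials $U_2$ and $l$ span those of degree at most $1$. So we obtain all polynomials of degree at most $3$, and the map $[\,,]:\rr^{16}\to\rr^4$ is a submersion at this point.
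\end{proof}

We call $(y_1,y_2,m)\in\mc M\times\rr$ a \emph{state}. The \emph{isotropic point} is the state $(y_1^0,y_2^0,\mu)$ together with the value $g=1/\mu$. Everything below takes place in a small neighbourhood of it. We treat $g$ as a free parameter and choose the other moduli as functions of $g$ and of the state.

\begin{lemma}\label{feedback}
Set $N=gm^2$. There are real analytic functions $a,b,c$ and a real analytic $2\times2$ matrix $M$, depending on the state and on $g$, such that
\begin{equation}\label{degree}
\mc Ay_j-l\sum_kM_{kj}y_k\in\mc E_0,\qquad j=1,2.
\end{equation}
At the isotropic point the moduli take the values \eqref{isovalues}.
\end{lemma}

\begin{proof}
We have $\pi_0y_1^0=(1,1,2\mu,2\mu)$ and $\pi_0y_2^0=(0,\lambda+3\mu,2\mu^2,2\mu(\lambda+2\mu))$. So the plane $\Pi$ spanned by $\pi_0y_1$ and $\pi_0y_2$ is a graph over $(V,U)$. It is Lagrangian for $[\,,]_\infty$, and is therefore given by
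\[
S=z_1V+z_2U,\qquad P=z_2V+z_3U,
\]
with $z_j$ analytic on $\mc M$. At the isotropic point $z_3=2\mu(\lambda+2\mu)/(\lambda+3\mu)\neq0$.

A matrix $M$ satisfying \eqref{degree} exists if and only if $\mc A_\infty\Pi\subset\Pi$, and it is then the matrix of $\mc A_\infty|_\Pi$. The bilinear form $[y,\mc A_\infty y']_\infty$ is symmetric and $\Pi$ is Lagrangian. So the inclusion holds if and only if
\[
[y,\mc A_\infty y]_\infty=aP^2+2bPV-(c+h)V^2+gS^2-2US
\]
vanishes on $\Pi$. The coefficients of $U^2$, $UV$ and $V^2$ give the equations
\[
az_3^2=2z_2-gz_2^2,\qquad bz_3=z_1-gz_1z_2-az_2z_3,\qquad c+h=az_2^2+2bz_2+gz_1^2 .
\]
These determine $a$, $b$ and $c$ successively and uniquely. By \eqref{isosol}, the values \eqref{isovalues} solve them at the isotropic point.
\end{proof}

Let $M^0$ be the value at $l=0$ of the matrix
\begin{equation}\label{triangular}
\begin{pmatrix}l-1&-D\\0&l+1\end{pmatrix}.
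\end{equation}
For a given function $g(t)$, consider the system
\begin{equation}\label{control}
\dot y_j=\mc Ay_j-\sum_k(lM+M^0)_{kj}\,y_k,\qquad \dot m=n(gm^2-m).
\end{equation}
By \eqref{degree}, the right side of the first equation lies in $\mc E_0$. By \eqref{symplectic}, the derivative of $[y_1,y_2]$ in this direction is $-(n-2+\tr(lM+M^0))[y_1,y_2]$, which vanishes on $\mc M$. So \eqref{control} is an analytic differential equation on the $13$-dimensional manifold of states. At the isotropic point $lM+M^0$ is the matrix \eqref{triangular}, so this point is an equilibrium by \eqref{isosol}. Each trajectory defines a positive definite tensor \eqref{TI} through Lemma \ref{feedback}.

\begin{proposition}\label{thirteen}
Consider a trajectory of \eqref{control} on $-\infty<t\leq0$ which, together with $g$, stays near the isotropic point and converges to it as $t\to-\infty$. Then the Cauchy data space of the associated tensor on the unit ball depends only on the state at $t=0$.
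\end{proposition}

\begin{proof}
For each mode we find all solutions of finite energy. An $H^1$ solution in the punctured ball is a solution in the ball, because a point has zero capacity.

Fix an integer $l\geq0$. By \eqref{control}, the vector $v_1y_1+v_2y_2$ solves \eqref{spheroidal} whenever $\dot v=(lM+M^0)v$. The vectors $y_1^0(l)$ and $y_2^0(l)$ are independent, since $U_2(l)>0$. We thus obtain a two-dimensional space of solutions, whose values at each time fill the span of $y_1(l)$ and $y_2(l)$.

Suppose $l\geq1$. As $t\to-\infty$, the matrix $lM+M^0$ tends to \eqref{triangular}, whose eigenvalues are non-negative. Hence $v=O(r^{-1/4})$, so $u=O(r^{-1/4})$ and $\nabla u=O(r^{-5/4})$. As $n\geq 3$, this gives $u\in H^1$. By uniqueness for the Dirichlet problem, the boundary values $(V,U)$ of these solutions fill $\rr^2$. The Cauchy data of the mode are therefore the span of $y_1(l)$ and $y_2(l)$ at $t=0$.

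Suppose $l=0$. The relation $[y_1,y_2]=0$ says that the $(U,P)$ components of $y_1$ and $y_2$ are proportional. Those of $y_2$ are close to $(n-2)\mu\,(1,n\lambda+2\mu)$. So they span a line at each time, and a non-zero solution of the equations for $(U,P)$ stays on these lines. It satisfies $\dot U/U=aP/U-bd\to1$ as $t\to-\infty$, so it has finite energy. The line at $t=0$ gives the Cauchy data of this mode.

Finally, $N=gm^2$ and $\dot m=n(N-m)$ imply that \eqref{toroidal} is solved by
\[
R=m(l-1)W,\qquad \dot W=\big(1+gm(l-1)\big)W .
\]
This solution is $O(r)$ and has finite energy. Its Cauchy data depend only on $m(0)$.

The modes span a dense subspace of the Dirichlet data, which completes the proof.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thE}.}
(i) After a translation and a dilation, $\Omega$ contains $\{r\leq2\}$. Let $\mc G\subset C_0^\infty(\frac12,1)$ be a subspace of dimension $N_0+13$. For small $\phi\in\mc G$, put $g=1/\mu+\phi(r)$. Solve \eqref{control} up to $r=2$, staying at the equilibrium for $r\leq\frac12$. This gives a smooth tensor $C_\phi$ on $\{r\leq2\}$, which tends to $C^{\rm iso}$ in $C^\infty$ as $\phi\to0$. Different $\phi$ give different tensors, since $g$ is one of the moduli.

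The state at $r=1$ is a smooth function of $\phi$ with values in a manifold of dimension $13$. In any neighbourhood of $0\in\mc G$, choose a point where its rank is largest. The rank is constant nearby, so the fibre through this point is locally a manifold of dimension at least $N_0$. For $\phi$ in this fibre, the tensors $C_\phi$ have the same Cauchy data on the unit ball by Proposition \ref{thirteen}. They also coincide for $1\leq r\leq2$, by uniqueness for \eqref{control}. Let $0\le\chi\le1$ be smooth, supported in $\{r<2\}$ and equal to $1$ for $r\leq1$. The tensors $\chi C_\phi+(1-\chi)C^{\rm iso}$ form the required family.

(ii) We may take $\Omega$ to be the unit ball. In analytic coordinates $X\in\rr^{13}$ centred at the isotropic state, and with $z=r^2$, equation \eqref{control} reads $2zX'=\mc F(X,\phi)$. Here $\mc F$ is analytic and $\mc F(0,0)=0$.

Let $\mc H_k$ be the Banach space of bounded holomorphic functions on $\{|z|<2\}$ which are real on the real axis and vanish to order $k$ at $0$. By the Schwarz lemma, the operator $\mc Jf(z)=\int_0^zf(w)\,dw/(2w)$ has norm at most $1/(2k)$ on $\mc H_k$. Fix $k\geq2$ with $2k>\|\pl_X\mc F(0,0)\|$. For small $\phi\in\mc H_k$, the implicit function theorem gives a small solution $X\in\mc H_k^{13}$ of $X=\mc J\mc F(X,\phi)$, depending smoothly on $\phi$.

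The moduli then differ from \eqref{isovalues} by $r^{2k}$ times analytic functions of $r^2$. Since \eqref{TI} is a polynomial of degree two in $\nu\otimes\nu$, the tensor $C_\phi$ is real analytic on $\{r^2<2\}$. Proposition \ref{thirteen} applies. We conclude by the same rank argument, with $\phi$ in a subspace of $\mc H_k$ of dimension $N_0+13$. \qed

\section{Cauchy Data Locally Determine a Generic Constant Tensor}\label{secR}

Let $\mc T$ be the space of constant complex tensors with the symmetries of an elasticity tensor. For $C\in\mc T$, put $C(\zeta)_{ik}=\sum C_{ijkl}\zeta_j\zeta_l$. A \emph{wave} for $C$ is a pair $(a,\zeta)\in\cc^n\times\cc^n$ with $C(\zeta)a=0$, so that $ae^{i\zeta\cdot x}$ is a solution. We say that $\xi\in\cc^n$ is \emph{determining} for $C$ if the only $T\in\mc T$ such that
\[
T(a,\zeta;a',\eta):=\sum T_{ijkl}\,a_i\zeta_j\,a'_k\eta_l=0
\]
for all waves $(a,\zeta)$, $(a',\eta)$ with $\zeta+\eta=\xi$ is $T=0$.

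The next proof combines a quadratic estimate with interpolation. For this general scheme see Stefanov--Uhlmann \cite{SU}.

\begin{proposition}\label{rigid}
Let $C^0$ be a constant elasticity tensor for which almost every $\xi\in\rr^n$ is determining. Then $C^0$ is locally rigid.
\end{proposition}

\begin{proof}
Assume $\mc C_C=\mc C_{C^0}$. Let $\delta=C-C^0$, extended by zero, and let $\delta_0=\|\delta\|_{L^\infty}$. The constants $c$ below depend only on $C^0$ and $\Omega$. Take two waves with $|a|=|a'|=1$ and $\xi=\zeta+\eta\in\rr^n$, and put $\rho=1+|\zeta|+|\eta|$. We first show that
\begin{equation}\label{quadratic}
|\hat\delta(-\xi)(a,\zeta;a',\eta)|\leq c\rho^{4n+2}\delta_0^2 .
\end{equation}

Let $u=e^{i\zeta\cdot x}(a+w)$ be the solution for $C$ with $w\in H_0^1(\Omega)$, and extend $w$ by zero. Equality of the tractions gives
\begin{equation}\label{identity}
\int C^0e(e^{i\zeta\cdot x}w):e(\varphi)=-\int\delta e(u):e(\varphi)\qquad\textrm{for all }\varphi\in C^\infty(\rr^n,\cc^n).
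\end{equation}
Thus $C^0(-i\nabla+\zeta)w=F$ in $\rr^n$, with $\|F\|_{H^{-1}}\leq c\rho^2\delta_0(1+\|w\|_{H^1})$. We multiply by the adjugate matrix and apply Lemma \ref{malgrange} to $\det C^0(\cdot+\zeta)$, whose principal part does not depend on $\zeta$. This gives
\[
\|w\|_{H^{1-2n}}\leq c\rho^{2n-2}\|F\|_{H^{-1}} .
\]
We use this bound at frequencies below a large multiple of $\rho$, and ellipticity at higher frequencies. The result is $\|w\|_{H^1}\leq c_1\rho^{4n}\delta_0(1+\|w\|_{H^1})$.

If $c_1\rho^{4n}\delta_0>\frac12$, then \eqref{quadratic} follows from the trivial bound $c\rho^2\delta_0$. Otherwise $\|w\|_{H^1}\leq2c_1\rho^{4n}\delta_0$. For $\varphi=a'e^{i\eta\cdot x}$ the left side of \eqref{identity} vanishes, so the left side of \eqref{quadratic} is at most $c\rho^2\delta_0\|w\|_{H^1}$. This proves \eqref{quadratic}.

For a determining $\xi\in\rr^n$, let $R(\xi)$ be the infimum of the numbers $R\geq1$ with the following property. There are $\dim\mc T$ pairs of waves as above, with sum $\xi$ and $\rho\leq R$, such that
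\[
|T|\leq R\max|T(a,\zeta;a',\eta)|\quad\textrm{for all }T\in\mc T,
\]
where the maximum is over these pairs. By the Tarski--Seidenberg theorem, $R$ is a semialgebraic function. Its graph therefore lies in an algebraic hypersurface $\sum_{j\leq m}Q_j(\xi)R^j=0$ with $Q_m\not\equiv0$, see \cite[Ch.~2]{BCR}. As $R\geq1$, we get $|Q_m|R\leq\sum_{j<m}|Q_j|$. By \eqref{quadratic}, there is then an $m'$ such that
\[
|Q_m(\xi)|^{4n+3}\,|\hat\delta(-\xi)|\leq c(1+|\xi|)^{m'}\delta_0^2\qquad\textrm{for almost every }\xi .
\]
Lemma \ref{malgrange} now gives $\|\delta\|_{H^{-s}(\rr^n)}\leq c\delta_0^2$ for a fixed integer $s$. By Lemma \ref{interpolation}, with $k\geq s+n/2$,
\[
\delta_0\leq c_2\big(h^{-k}\delta_0^2+h^k\|\delta\|_{C^k(\overline\Omega)}\big),\qquad 0<h<h_0 .
\]
If $\delta_0$ is small and non-zero, we may take $h^k=2c_2\delta_0$, which gives $\|\delta\|_{C^k(\overline\Omega)}\geq1/(4c_2^2)$. So $\delta=0$ when its $C^k$ norm is small.
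\end{proof}

\begin{lemma}\label{generic}
Let $n\geq3$. There is a non-zero polynomial $\Theta$ on $\mc T\times\cc^n$ such that $\xi$ is determining for $C$ whenever $\Theta(C,\xi)\neq0$.
\end{lemma}

\begin{proof}
The set of $(C,\xi)$ with $\xi$ determining for $C$ is constructible by Chevalley's theorem. So it suffices to show that it has non-empty interior in the usual topology. Call $(\zeta,\eta)$ \emph{regular} if $\det C(\cdot)$ vanishes at $\zeta$ and at $\eta$ with linearly independent differentials. The kernels of $C(\zeta)$ and $C(\eta)$ are then lines. By the implicit function theorem, a regular pair and its kernels can be followed continuously when $C$ and $\xi=\zeta+\eta$ are perturbed. It is thus enough to find one $(C,\xi)$ for which the regular pairs alone force $T=0$.

Take $C_{iiii}=n$ and, for $i\neq j$, $C_{ijij}=C_{ijji}=-C_{iijj}=1$, with all other entries zero. Then $C(\zeta)$ is diagonal, with entries $q_i(\zeta)=\zeta\cdot\zeta+(n-1)\zeta_i^2$. These quadratic forms are irreducible and pairwise non-proportional. Each variety $\{q_i(\zeta)=q_k(\eta)=0\}$ is irreducible of dimension $2n-2$, and its non-regular pairs form a proper subvariety. For generic $\xi$, the non-regular pairs with sum $\xi$ therefore form a set of dimension at most $n-3$. Fix such a $\xi$, with all $\xi_j$ and all $q_i(\xi)$ non-zero.

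Every component of $\{\zeta;\ q_i(\zeta)=q_k(\xi-\zeta)=0\}$ has dimension at least $n-2$. So the regular pairs are dense in this set, and at them the two equations have independent differentials. A generically reduced complete intersection is reduced \cite[Ch.~18]{Ei}, so the two equations generate a radical ideal. Suppose that $T$ vanishes on the regular pairs with sum $\xi$, and put $T^{ik}(\zeta,\eta)=\sum T_{ijkl}\zeta_j\eta_l$. Then $T^{ik}(\zeta,\xi-\zeta)$ belongs to this ideal. Recall that if $f_1,f_2$ have coprime leading forms, then every $f\in(f_1,f_2)$ can be written $g_1f_1+g_2f_2$ with $\deg g_jf_j\leq\deg f$.

For $i\neq k$, this gives $T^{ik}(\zeta,\xi-\zeta)=\alpha q_i(\zeta)+\alpha' q_k(\xi-\zeta)$ with constants $\alpha,\alpha'$. Taking $\zeta=0$ and $\zeta=\xi$ shows that $\alpha=\alpha'=0$. Hence $T^{ik}(\zeta,\zeta)=0$, that is
\begin{equation}\label{skew}
T_{ijkl}=-T_{ilkj}\qquad (i\neq k).
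\end{equation}
In particular $T_{jijk}=T_{ijkj}=0$ for $i\neq k$, so each symmetric form $T^{jj}$ is diagonal.

For $i=k$, the ideal is generated by $q_i(\zeta)$ and $q_i(\xi)-v\cdot\zeta$, where $v=\nabla q_i(\xi)$ has no zero entry. So
\[
T^{ii}(\zeta,\xi-\zeta)=\alpha q_i(\zeta)+(q_i(\xi)-v\cdot\zeta)(\alpha'+X\cdot\zeta)
\]
for some constants $\alpha,\alpha'$ and $X\in\cc^n$. The off-diagonal quadratic terms give $X_j/v_j=-X_l/v_l$ for all $j\neq l$, hence $X=0$ since $n\geq3$. Taking $\zeta=0$ and then $\zeta=\xi$ gives $\alpha'=\alpha=0$. So $T^{ii}=0$, and \eqref{skew} holds for all $i,k$. A tensor which is symmetric in $(i,j)$ and skew in $(j,l)$ is zero.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thR}.}
If $n\geq3$, the real tensors with $\Theta(C^0,\cdot)\equiv0$ form a proper algebraic subset. Proposition \ref{rigid} applies to all other constant elasticity tensors.

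Let $n=2$. A symmetric matrix $\sigma$ satisfies $\sigma\zeta=0$, with $\zeta\neq 0$, exactly when it is a multiple of $\sigma_\zeta=\zeta^\perp\otimes\zeta^\perp$. A symmetric matrix $e$ is of the form ${\rm sym}(a\otimes\zeta)$ exactly when $e:\sigma_\zeta=0$. So non-trivial waves correspond to the zeros of the quartic $(C^0)^{-1}\sigma_\zeta:\sigma_\zeta$, which is positive for real $\zeta\neq0$. Their strains are the multiples of $(C^0)^{-1}\sigma_\zeta$.

Suppose that the quartic vanishes on four distinct lines, with strains $e^1,\dots,e^4$. Any three of these form a basis of the symmetric matrices. For $j\neq k$, every real $\xi\neq0$ is a sum of non-zero vectors on the $j$-th and $k$-th lines. If $Te^j:e^k=0$ for all $j\neq k$, then $Te^j=0$ for every $j$, and so $T=0$. Thus every real $\xi\neq0$ is determining, in agreement with \cite{Ik}, and $C^0$ is locally rigid by Proposition \ref{rigid}.

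Otherwise the quartic is the square of a positive definite quadratic form. A linear change of variables, which preserves both the class of elasticity tensors and equality of Cauchy data, makes it a multiple of $(\zeta\cdot\zeta)^2$. A quadratic form on symmetric $2\times2$ matrices is determined by its values on matrices of rank one, up to a multiple of the determinant. Hence $(C^0)^{-1}\sigma:\sigma$ is a combination of $(\tr\sigma)^2$ and $\det\sigma$, and $C^0$ is isotropic. By Theorem \ref{thP}, with $G-\mu$ small and non-zero, isotropic tensors and their linear images are not locally rigid. \qed

\section{Appendix}

We prove the two estimates used in Section \ref{secR}. The first is the classical inequality of Malgrange and H\"ormander, for which we need to know how the constant depends on the polynomial.

\begin{lemma}\label{malgrange}
Let $p$ be a non-zero polynomial with principal part $p_m$, let $K\subset\rr^n$ be compact, and let $s\in\rr$. There is a constant $c$, depending only on $p_m$, $K$ and $s$, such that $\|w\|_{H^s}\leq c\|p(-i\nabla)w\|_{H^s}$ for all distributions $w$ supported in $K$.
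\end{lemma}

\begin{proof}
Let $f=p(-i\nabla)w$, and choose $v\in\rr^n$ with $p_m(v)\neq0$. For fixed $\xi$, write $p(\xi+zv)=p_m(v)\prod(z-z_j)$. On $|z|=1$ we have $|z-z_j|=|1-\bar z_jz|$. The mean value property of $\hat w(\xi+zv)\prod(1-\bar z_jz)$ therefore gives
\[
|p_m(v)\hat w(\xi)|\leq\frac1{2\pi}\int_0^{2\pi}|\hat f(\xi+e^{it}v)|\,dt .
\]
Now $\hat f(\cdot+zv)$ is the Fourier transform of $e^{-izv\cdot x}f$. Since $f$ is supported in $K$, the $H^s$ norm of this product is at most $c\|f\|_{H^s}$ for $|z|=1$. Minkowski's inequality ends the proof.
\end{proof}

\begin{lemma}\label{interpolation}
Let $s\geq0$ and $k\geq s+n/2$ be integers. There are $c,h_0>0$ such that, for $f\in C^k(\overline\Omega)$ extended by zero and $0<h<h_0$,
\[
\|f\|_{L^\infty}\leq c\big(h^{-k}\|f\|_{H^{-s}(\rr^n)}+h^k\|f\|_{C^k(\overline\Omega)}\big).
\]
\end{lemma}

\begin{proof}
There are finitely many truncated open cones such that every $x\in\overline\Omega$ satisfies $x+\Gamma\subset\Omega$ for one of them, $\Gamma$. For each cone choose $\chi\in C_0^\infty(\Gamma)$ with integral $1$ and vanishing moments of orders $1,\dots,k-1$. By Taylor's formula, $f(x)$ differs from $\int f(x+hy)\chi(y)\,dy$ by at most $ch^k\|f\|_{C^k(\overline\Omega)}$. The integral is bounded by $ch^{-s-n/2}\|f\|_{H^{-s}}$.
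\end{proof}

\end{document}
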